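\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Notational Conventions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tv}[1]{\|#1\|}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{The Boolean Reflection Problem for Frames}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper characterizes the frames that have a reflection in the category of complete Boolean algebras. Every frame $L$ embeds in its assembly $NL$, where the elements of $L$ acquire complements. Transfinite iteration produces the assembly tower
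$$
L \longrightarrow NL \longrightarrow N^{2}L \longrightarrow \cdots \longrightarrow N^{\alpha}L \longrightarrow \cdots .
$$
The tower stops if it reaches a Boolean frame, and that frame is then the reflection of $L$. The main theorem says that a tower which stops at all has already stopped at $N^{3}L$. More precisely, \emph{$L$ has a Boolean reflection if and only if $N^{3}L$ is Boolean}. The exponent $3$ is best possible.

The problem is an old one in the theory of locales. The assembly goes back to Isbell \cite{Isbell}. It follows from the theorem of Gaifman \cite{Gaifman} and Hales \cite{Hales} that some towers never stop; see \cite[II.2.10]{Stone}. This raises two questions. One is to describe the frames whose towers do stop, and is known as the reflection problem. The other is to find the ordinals at which a tower can stop. The frames with $NL$ Boolean were described by Beazer and Macnab \cite{BM} and, for spaces, by Simmons \cite{Simmons80}. The closest earlier work is the thesis of Wilson \cite{Wilson}, together with the papers of Plewe \cite{Plewe} and Simmons \cite{Simmons14}. These study the next stages of the tower, and examples are known which stop at the third stage. As far as we know, no example stopping later had been found, and no upper bound for the stopping stage, finite or infinite, had been proved. Both questions are answered here.

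The method is Boolean localization. Jardine \cite{Jardine} and Meadows \cite{Meadows} use a surjection from the sheaves on a complete Boolean algebra as a substitute for the points of a topos, and they test local weak equivalences by pulling back along it. For that purpose any one Boolean localization will do. Here the same substitute points are used to test sublocales, and the Boolean algebra is allowed to vary. If $N^{3}L$ is not Boolean, then the locale of $L$ has sublocales which can be split, again and again, into two dense families. A Boolean-valued point can be steered through these families so that it records any prescribed sequence of truth values. The Gaifman--Hales theorem then rules out a reflection.

Section 1 collects the facts about the assembly that are needed, including a sufficient condition for a second assembly to be Boolean (Corollary \ref{cor:second}). Section 2 describes Boolean-valued points and a way of constructing them from partially ordered sets. The material in these two sections is standard.

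Section 3 proves the main theorem, which also gives two criteria in terms of sublocales alone. Section 4 shows that the same condition decides whether a locale has a Boolean localization that survives every base change, and whether a frame has only a set of epimorphisms out of it. It ends with an example whose tower stops exactly at the third stage.

\begin{definition*}
The ambient set theory is ZFC. Frame homomorphisms preserve finite meets and arbitrary joins. A frame is \textbf{Boolean} if it is a complete Boolean algebra. The frame homomorphisms between Boolean frames are the complete Boolean homomorphisms. A locale is called Boolean if its frame is. Throughout, $X$ is a locale with frame $L$, and elements of $L$ are identified with open sublocales.

Write $j_{D}$ for the nucleus of a sublocale $D$. Thus $D \subseteq E$ if and only if $j_{E} \le j_{D}$, and $j_{D \cap E} = j_{D} \vee j_{E}$. For $U, V \in L$, one has $U \cap D \subseteq V$ if and only if $U \le j_{D}(V)$. All intersections are intersections of sublocales. Say that $D$ \textbf{meets} $E$ if $D \cap E \neq \emptyset$, and that they are \textbf{disjoint} otherwise. An open $U$ meets $D$ if and only if $U \not\le j_{D}(0)$, so a join of opens meets $D$ only if one of them does. A sublocale $E \subseteq D$ is \textbf{dense} in $D$ if every open that meets $D$ meets $E$. Write $\overline{E}$ for the closure of $E$.

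A sublocale is \textbf{locally closed} if it is the intersection of an open and a closed sublocale. A \textbf{part} of $D$ is a nonempty sublocale of the form $D \cap C$ with $C$ locally closed. Note that a part of a part of $D$ is a part of $D$.
\end{definition*}

\section{Preliminaries on the Assembly}

\begin{definition}
The \textbf{assembly} $NL$ is the set of nuclei on $L$, ordered pointwise. Write $\eta : L \rightarrow NL$ for the map that sends $U$ to the nucleus $U \vee -$.
\end{definition}

The following facts are proved in \cite[II.2.5--II.2.9]{Stone}.

\begin{theorem}\label{thm:assembly}
$NL$ is a frame and $\eta$ is an injective frame homomorphism. It is an isomorphism if and only if $L$ is Boolean. Moreover:
\begin{enumerate}
\item Each $\eta(U)$ has a complement, namely the nucleus of the open sublocale $U$.
\item Every nucleus $j$ satisfies $j = \bigvee_{V \in L} \big( \eta(jV) \wedge \neg \eta(V) \big)$.
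\item A frame homomorphism $L \rightarrow M$ whose values are all complemented extends uniquely along $\eta$.
\end{enumerate}
\end{theorem}

\begin{definition}
The \textbf{dissolution} $X^{d}$ is the locale with frame $NL$. For a sublocale $D$ of $X$, write $D^{d}$ for the closed sublocale of $X^{d}$ complementary to the open $j_{D} \in NL$.
\end{definition}

\begin{lemma}\label{lem:diss}
Let $C, D, E$ be sublocales of $X$.
\begin{enumerate}
\item The map $D \mapsto D^{d}$ is an order isomorphism from the sublocales of $X$ to the closed sublocales of $X^{d}$. In particular it preserves $\emptyset$ and intersections.
\item If $C$ is locally closed, then $C^{d}$ is open. The opens of this form are a basis of $X^{d}$.
\item If $D$ is Boolean, then so is $D^{d}$.
\item If $D \not\subseteq E$, then some part of $D$ is disjoint from $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement 1 is immediate from the definition. If $C$ is the intersection of the open $V$ with the closed complement of $U$, then $j_{C} = \neg\eta(V) \vee \eta(U)$. Hence $C^{d}$ is the open $\eta(V) \wedge \neg\eta(U)$, and statement 2 follows from Theorem \ref{thm:assembly}(2).

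The frame of $D^{d}$ consists of the nuclei above $j_{D}$. These correspond to the sublocales of $D$, so they form the assembly of the frame of $D$. This gives statement 3.

If $D \not\subseteq E$, then $D^{d}$ meets the open complement of $E^{d}$. It therefore meets a basic open $C^{d}$ that is disjoint from $E^{d}$. The part $D \cap C$ is as required in statement 4.
\end{proof}

The next lemma is one half of the criterion of \cite{BM}.

\begin{lemma}\label{lem:scattered}
Suppose that every nonempty closed sublocale of $X$ has a nonempty open Boolean sublocale. Then $X^{d}$ is Boolean.
\end{lemma}

\begin{proof}
Let $W$ be the join of the Boolean open sublocales of $X^{d}$. Each of these lies below $G \vee \neg G$ for every open $G$ of $X^{d}$, so it suffices to show that $W = 1$.

Let $U$ be the largest element of $L$ with $\eta(U) \le W$, and suppose that $U \neq 1$. The closed complement $F$ of $U$ has a nonempty Boolean sublocale $F \cap V$ with $V \in L$. By Lemma \ref{lem:diss}, the open $(F \cap V)^{d} = \eta(V) \wedge \neg\eta(U)$ is Boolean, so it lies below $W$. It follows that $\eta(V) \le W$. Thus $V \le U$, which contradicts $F \cap V \neq \emptyset$.
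\end{proof}

\begin{corollary}\label{cor:second}
If every nonempty sublocale of a locale $Y$ has a Boolean part, then $Y^{dd}$ is Boolean.
\end{corollary}

\begin{proof}
A nonempty closed sublocale of $Y^{d}$ has the form $S^{d}$ with $S \neq \emptyset$. If $S \cap C$ is a Boolean part of $S$, then $S^{d} \cap C^{d}$ is a nonempty open Boolean sublocale of $S^{d}$. Apply Lemma \ref{lem:scattered} to $Y^{d}$.
\end{proof}

\begin{definition}
Put $N^{0}L = L$ and $N^{\alpha+1}L = N(N^{\alpha}L)$, and take colimits of frames at limit ordinals. The \textbf{height} of $L$ is the least $\alpha$ for which $N^{\alpha}L$ is Boolean, or $\infty$ if there is none. A \textbf{Boolean reflection} of $L$ is a homomorphism $L \rightarrow R$ to a Boolean frame through which every homomorphism from $L$ to a Boolean frame factors uniquely.
\end{definition}

\begin{lemma}\label{lem:tower}
If $N^{\alpha}L$ is Boolean, then $L \rightarrow N^{\alpha}L$ is a Boolean reflection, and the tower is constant from $\alpha$ on.
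\end{lemma}

\begin{proof}
By Theorem \ref{thm:assembly}(3) and transfinite induction, a homomorphism from $L$ to a Boolean frame extends uniquely to each $N^{\beta}L$. The last claim holds because $\eta$ is invertible for Boolean frames.
\end{proof}

\section{Preliminaries on Boolean Localization}

\begin{definition}
A \textbf{Boolean point} of $X$ is a frame homomorphism $f : L \rightarrow B$ with $B$ Boolean. Call it a \textbf{Boolean localization} if it is injective. Write $\gen{f}$ for the complete subalgebra of $B$ generated by $f(L)$.
\end{definition}

A Boolean point is injective exactly when the geometric morphism $\mathbf{Sh}(B) \rightarrow \mathbf{Sh}(X)$ is surjective, so the terminology agrees with that of \cite{Jardine, Meadows}. The first statement below is the localic case of Barr's theorem; see \cite[IX.9]{MM}.

\begin{lemma}\label{lem:barr}
Every locale has a Boolean localization. For every Boolean point $f$, the induced map $L \rightarrow \gen{f}$ is an epimorphism of frames.
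\end{lemma}

\begin{proof}
The nucleus $\neg\neg$ on $NL$ has a Boolean quotient and fixes the complemented elements $\eta(U)$. Hence the composite of $\eta$ with the quotient map is injective.

Frame homomorphisms preserve joins and complements. So the elements on which two homomorphisms out of $\gen{f}$ agree form a complete subalgebra.
\end{proof}

\begin{definition}
Let $f : L \rightarrow B$ be a Boolean point, and let $\bar{f} : NL \rightarrow B$ be its extension. The \textbf{truth value} of a sublocale $D$ at $f$ is
$$
\tv{D}_{f} = \neg \bar{f}(j_{D}).
$$
\end{definition}

\begin{lemma}\label{lem:truth}
Let $D, E$ be sublocales of $X$.
\begin{enumerate}
\item $\tv{D}_{f} = \bigwedge_{V \in L} \big( \neg f(j_{D}V) \vee f(V) \big)$. In particular, $\tv{D}_{f} \in \gen{f}$.
\item $\tv{D \cap E}_{f} = \tv{D}_{f} \wedge \tv{E}_{f}$ and $\tv{\emptyset}_{f} = 0$.
\end{enumerate}
\end{lemma}

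\begin{proof}
For statement 1, apply $\bar{f}$ to the formula of Theorem \ref{thm:assembly}(2). Statement 2 holds because $\bar{f}$ preserves joins and the top element.
\end{proof}

\begin{definition}\label{def:ro}
Let $P$ be a partially ordered set, and call $q$ an \textbf{extension} of $p$ if $q \le p$. Write $RO(P)$ for the Boolean frame obtained as the quotient of the frame of down-sets of $P$ by the nucleus $\neg\neg$. Write $Q \mapsto [Q]$ for the quotient homomorphism.
\end{definition}

For down-sets $Q$ and $Q'$, one has $[Q] \le [Q']$ if and only if every element of $Q$ has an extension in $Q'$. In particular, $[Q] = 0$ only if $Q$ is empty.

\begin{lemma}\label{lem:forcing}
Let $K$ be a frame and $w : P \rightarrow K \setminus \{0\}$ an order-preserving map. Suppose that whenever $w(p) \le \bigvee_{i} V_{i}$, there are an extension $q$ of $p$ and an index $i$ with $w(q) \le V_{i}$. Then
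$$
V \longmapsto [\{p \in P : w(p) \le V\}]
$$
is a frame homomorphism $K \rightarrow RO(P)$.
\end{lemma}

\begin{proof}
The map preserves finite meets, because both $V \mapsto \{p : w(p) \le V\}$ and $[-]$ do. In particular it preserves the order. The hypothesis says that the image of $\bigvee_{i} V_{i}$ lies below the join of the images of the $V_{i}$.
\end{proof}

The following form of the Gaifman--Hales theorem is due to Kripke \cite{Kripke}, who built on Solovay's proof \cite{Solovay}.

\begin{theorem}\label{thm:kripke}
Every complete Boolean algebra is isomorphic to a complete subalgebra of one that is generated, as a complete Boolean algebra, by countably many elements.
\end{theorem}

\section{Existence of the Boolean Reflection}

\begin{definition}\label{def:families}
Say that a sublocale $E \subseteq D$ is \textbf{thin} in $D$ if it contains no part of $D$. Let $\mathcal{P}$ be a nonempty set of nonempty sublocales of $X$. Call $\mathcal{P}$ a \textbf{perfect family} if the following hold:
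\begin{enumerate}
\item[(P1)] Every part of a member of $\mathcal{P}$ is in $\mathcal{P}$.
\item[(P2)] Every $D \in \mathcal{P}$ contains a member of $\mathcal{P}$ that is thin in $D$.
\end{enumerate}
Call $\mathcal{P}$ a \textbf{splitting family} if for each $D \in \mathcal{P}$ there are subsets $\mathcal{A}_{0}(D)$ and $\mathcal{A}_{1}(D)$ of $\mathcal{P}$, consisting of sublocales of $D$, such that the following hold:
\begin{enumerate}
\item[(S1)] The two subsets have no member in common, and the members of their union are pairwise disjoint.
\item[(S2)] Every open that meets $D$ meets a member of $\mathcal{A}_{0}(D)$ and a member of $\mathcal{A}_{1}(D)$.
\end{enumerate}
\end{definition}

The second notion is a relative of Hewitt's resolvability \cite{Hewitt}, with members of $\mathcal{P}$ in place of points. Here is the main result, whose proof occupies the rest of this section.

\begin{theorem}\label{thm:main}
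For a locale $X$ with frame $L$, the following are equivalent:
\begin{enumerate}
\item $N^{3}L$ is Boolean.
\item $N^{\alpha}L$ is Boolean for some ordinal $\alpha$.
\item $L$ has a Boolean reflection.
\item The algebras $\gen{f}$, for $f$ a Boolean point of $X$, have bounded cardinality.
\item $X$ has no splitting family.
\item $X$ has no perfect family.
\end{enumerate}
If these conditions fail, then for every nontrivial complete Boolean algebra $A$ there is an epimorphism from $L$ to a Boolean frame that contains $A$ as a complete subalgebra.
\end{theorem}

\begin{lemma}\label{lem:perfect}
If $N^{3}L$ is not Boolean, then $X$ has a perfect family.
\end{lemma}

\begin{proof}
Put $Y = X^{d}$, so that $N^{3}L$ is the frame of $Y^{dd}$. By Corollary \ref{cor:second}, $Y$ has a nonempty sublocale $S$ with no Boolean part. Let $\mathcal{P}$ be the set of nonempty sublocales $D$ of $X$ such that $S \cap D^{d}$ is dense in $D^{d}$.

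If $F$ is a nonempty sublocale of $S$, then its closure in $Y$ is $E^{d}$ for a unique sublocale $E$ of $X$, by Lemma \ref{lem:diss}(1). Since $F \subseteq S \cap E^{d}$ and $F$ is dense in $E^{d}$, we have $E \in \mathcal{P}$. Taking $F = S$ shows that $\mathcal{P}$ is nonempty.

To check (P1), let $D \in \mathcal{P}$ and let $D \cap C$ be a part of $D$. Suppose that an open $G$ of $Y$ meets $(D \cap C)^{d} = D^{d} \cap C^{d}$. Then $G \cap C^{d}$ is an open that meets $D^{d}$, so it meets $S \cap D^{d}$. Thus $G$ meets $S \cap (D \cap C)^{d}$.

To check (P2), let $D \in \mathcal{P}$ and put $T = S \cap D^{d}$. This is a part of $S$, so it is not Boolean. Hence there is an open $W$ of $Y$ such that $W \cap T$ is dense in $T$ and $T \not\subseteq W$. Indeed, choose $W$ so that $W \cap T = G \vee \neg G$, where $G$ is an uncomplemented element of the frame of $T$. Let $K$ be the closed complement of $W$. Then $T \cap K$ is a nonempty sublocale of $S$, so its closure is $E^{d}$ for some $E \in \mathcal{P}$. We have
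$$
E^{d} \subseteq D^{d} \cap K,
$$
and in particular $E \subseteq D$.

Suppose that $E$ contains a part $D \cap C$ of $D$. The open $C^{d}$ meets $D^{d}$. By the two density statements, it meets $T$ and therefore meets $W \cap T$. On the other hand,
$$
C^{d} \cap W \cap T \subseteq (D \cap C)^{d} \cap W \subseteq E^{d} \cap W \subseteq K \cap W = \emptyset.
$$
This contradiction shows that $E$ is thin in $D$.
\end{proof}

The next lemma is the step that uses the third assembly. A thin sublocale is dense in its own closure, but it leaves room for a disjoint part inside every open of that closure.

\begin{lemma}\label{lem:split}
Every perfect family is a splitting family.
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be a perfect family and fix $D \in \mathcal{P}$. Call a part $C$ of $D$ \emph{good} if some member of $\mathcal{P}$ is both dense and thin in $C$.

Every part $C'$ of $D$ contains a good part. Indeed, $C' \in \mathcal{P}$ by (P1), so (P2) gives $E \in \mathcal{P}$ that is thin in $C'$. Put $C = C' \cap \overline{E}$. This is a part of $C'$ in which $E$ is dense. Each part of $C$ is a part of $C'$, so $E$ is also thin in $C$.

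By Zorn's lemma, choose a maximal set $\{C_{i} : i \in I\}$ of pairwise disjoint good parts of $D$. By maximality and the previous paragraph, every part of $D$ meets some $C_{i}$. For each $i$, choose $E_{i} \in \mathcal{P}$ that is dense and thin in $C_{i}$, and put
$$
\mathcal{A}_{0}(D) = \{E_{i} : i \in I\}.
$$
Let $\mathcal{A}_{1}(D)$ be a maximal set of pairwise disjoint parts of $D$, each of which is disjoint from all the $E_{i}$. It is a subset of $\mathcal{P}$ by (P1). Condition (S1) holds by construction.

To check (S2), let $U$ be an open that meets $D$. Then $U \cap D$ is a part of $D$, so $U$ meets some $C_{i}$. Since $E_{i}$ is dense in $C_{i}$, the open $U$ meets $E_{i}$. Since $E_{i}$ is thin in $C_{i}$, it does not contain the part $U \cap C_{i}$. By Lemma \ref{lem:diss}(4), there is a part $C$ of $U \cap C_{i}$ that is disjoint from $E_{i}$. It is also disjoint from $E_{k}$ for $k \neq i$, because $C \subseteq C_{i}$ and $E_{k} \subseteq C_{k}$. By maximality, $C$ meets a member of $\mathcal{A}_{1}(D)$. As $C \subseteq U$, so does $U$.
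\end{proof}

The following construction is a forcing argument. It adapts the familiar device of coding a binary sequence by a branch through a tree of disjoint sets.

\begin{lemma}\label{lem:code}
Suppose that $X$ has a splitting family. Let $A$ be a nontrivial complete Boolean algebra, generated as such by a sequence $(a_{n})_{n \in \mathbb{N}}$. Then $A$ is isomorphic to a complete subalgebra of $\gen{f}$ for some Boolean point $f$ of $X$.
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be a splitting family. Fix $D_{*} \in \mathcal{P}$, and fix sets $\mathcal{A}_{0}(D)$ and $\mathcal{A}_{1}(D)$ for every $D \in \mathcal{P}$. A \emph{path of length $n$} is a sequence $s = (D_{0}, \dots, D_{n})$ with $D_{0} = D_{*}$ and
$$
D_{m+1} \in \mathcal{A}_{\epsilon_{m}(s)}(D_{m}) \qquad (m < n)
$$
for some $\epsilon_{m}(s) \in \{0, 1\}$. The digits $\epsilon_{m}(s)$ are determined by $s$, by (S1). Put $D(s) = D_{n}$. If $t$ prolongs $s$, then $D(t) \subseteq D(s)$. If $s$ and $t$ are distinct paths of the same length, then $D(s)$ and $D(t)$ are disjoint; to see this, apply (S1) at the first place where they differ.

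Write $a_{m}^{1} = a_{m}$ and $a_{m}^{0} = \neg a_{m}$. Let $P$ be the set of triples $(a, s, U)$, where $s$ is a path of some length $n$, $U \in L$ meets $D(s)$, and $a \in A$ satisfies
$$
0 \neq a \le \bigwedge_{m < n} a_{m}^{\epsilon_{m}(s)}.
$$
Put $(a', s', U') \le (a, s, U)$ if $a' \le a$, the path $s'$ equals or prolongs $s$, and $U' \le U$. Let $B = RO(P)$, and define $e : A \rightarrow B$ and $f : L \rightarrow B$ by
$$
e(b) = [\{(a, s, U) \in P : a \le b\}], \qquad f(V) = [\{(a, s, U) \in P : U \le V\}].
$$

Both maps are frame homomorphisms, by Lemma \ref{lem:forcing}. Indeed, let $(a, s, U) \in P$. If $a \le \bigvee_{i} b_{i}$, then some $a \wedge b_{i}$ is nonzero, and $(a \wedge b_{i}, s, U)$ is an extension. If $U \le \bigvee_{i} V_{i}$, then some $U \wedge V_{i}$ meets $D(s)$, and $(a, s, U \wedge V_{i})$ is an extension. The map $e$ is injective, since $(b, (D_{*}), 1) \in P$ for every $b \neq 0$. It remains to show that $e(A) \subseteq \gen{f}$.

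For a path $s$, let $Q_{s}$ be the down-set of all $(a, t, U) \in P$ such that $t$ equals or prolongs $s$. We first show that
\begin{equation}\label{eq:below}
[Q_{s}] \le \tv{D(s)}_{f}.
\end{equation}
By Lemma \ref{lem:truth}(1), it suffices to prove that $[Q_{s}] \wedge f(j_{D(s)}V) \le f(V)$ for each $V \in L$. Let $(a, t, U) \in Q_{s}$ satisfy $U \le j_{D(s)}V$. Then
$$
\emptyset \neq U \cap D(t) \subseteq U \cap D(s) \subseteq V.
$$
Hence $U \wedge V$ meets $D(t)$, and $(a, t, U \wedge V)$ is an extension whose last entry lies below $V$. This proves (\ref{eq:below}).

Next, for every $n$,
\begin{equation}\label{eq:cover}
\bigvee \{[Q_{s}] : s \text{ has length } n\} = 1.
\end{equation}
Indeed, let $(a, t, U) \in P$, where $t$ has length $m$. Choose $\epsilon$ with $a \wedge a_{m}^{\epsilon} \neq 0$. By (S2), $U$ meets some member of $\mathcal{A}_{\epsilon}(D(t))$. Let $t'$ be the path obtained by appending this member to $t$. Then $(a \wedge a_{m}^{\epsilon}, t', U)$ is an extension whose path has length $m+1$. Repeating this step gives an extension whose path has length at least $n$, which proves (\ref{eq:cover}).

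As $s$ ranges over the paths of length $n$, the values $\tv{D(s)}_{f}$ are pairwise disjoint, by Lemma \ref{lem:truth}(2). Together with (\ref{eq:below}) and (\ref{eq:cover}), this gives
$$
[Q_{s}] = \tv{D(s)}_{f} \in \gen{f}.
$$
Finally, if $s$ has length $n+1$, then $[Q_{s}] \le e(a_{n}^{\epsilon_{n}(s)})$ by the definition of $P$. So (\ref{eq:cover}) implies that
$$
e(a_{n}) = \bigvee \{[Q_{s}] : s \text{ has length } n+1 \text{ and } \epsilon_{n}(s) = 1\} \in \gen{f}.
$$
Thus $e^{-1}(\gen{f})$ is a complete subalgebra of $A$ that contains every $a_{n}$, and so it is all of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication $1 \Rightarrow 2$ is trivial, and $2 \Rightarrow 3$ is Lemma \ref{lem:tower}.

Suppose that $L \rightarrow R$ is a Boolean reflection. A Boolean point $f : L \rightarrow B$ factors through a complete homomorphism $R \rightarrow B$. Its image is a complete subalgebra containing $f(L)$, so $|\gen{f}| \le |R|$. This proves $3 \Rightarrow 4$.

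If $X$ has a splitting family, then by Theorem \ref{thm:kripke} and Lemma \ref{lem:code}, every nontrivial complete Boolean algebra is isomorphic to a complete subalgebra of some $\gen{f}$. This proves $4 \Rightarrow 5$. Since $L \rightarrow \gen{f}$ is an epimorphism by Lemma \ref{lem:barr}, it also proves the final assertion of the theorem.

The implication $5 \Rightarrow 6$ is Lemma \ref{lem:split}, and $6 \Rightarrow 1$ is Lemma \ref{lem:perfect}.
\end{proof}

\section{Base Change, Epimorphisms, and an Example}

The link between the assembly tower and epimorphisms of frames was studied by Madden and Molitor \cite{MadMol}. Theorem \ref{thm:main} turns it into a condition on $N^{3}L$. The lemma below is standard.

\begin{lemma}\label{lem:amalgam}
Let $B_{0}$ be a complete subalgebra of a Boolean frame $B$, and let $b \in B \setminus B_{0}$. Then there are frame homomorphisms $u, v$ out of $B$ that agree on $B_{0}$ and differ at $b$.
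\end{lemma}

\begin{proof}
Write $\pi(x)$ for the least element of $B_{0}$ above $x$. Then $\pi(x \wedge c) = \pi(x) \wedge c$ for $c \in B_{0}$. Let $P$ be the set of pairs $(x, y)$ of nonzero elements of $B$ with $\pi(x) = \pi(y)$, ordered componentwise. If $(x, y) \in P$ and $0 \neq x' \le x$, then $(x', y \wedge \pi(x'))$ is an extension. The same holds with the two entries interchanged. So Lemma \ref{lem:forcing} applies to both projections, and gives homomorphisms $u, v : B \rightarrow RO(P)$.

For $c \in B_{0}$ and $(x, y) \in P$, one has $x \le c$ if and only if $y \le c$. Thus $u$ and $v$ agree on $B_{0}$. Now put $c = \pi(b) \wedge \pi(\neg b)$. If $c = 0$, then $\pi(b) \le \neg\pi(\neg b) \le b$, which contradicts $b \notin B_{0}$. So $c \neq 0$ and $(b \wedge c, \neg b \wedge c) \in P$. Therefore $u(b) \wedge \neg v(b) \neq 0$.
\end{proof}

\begin{theorem}\label{thm:stable}
The following are equivalent:
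\begin{enumerate}
\item $N^{3}L$ is Boolean.
\item There is a Boolean localization $L \rightarrow R$ such that, for every frame homomorphism $L \rightarrow M$, the map from $M$ to the pushout $M \sqcup_{L} R$ is injective.
\item The codomains of the epimorphisms of frames with domain $L$ have bounded cardinality.
\end{enumerate}
In this case one can take $R = N^{3}L$ in statement 2, and $|N^{3}L|$ is a bound in statement 3.
\end{theorem}

\begin{proof}
Suppose that $R = N^{3}L$ is Boolean, so that $L \rightarrow R$ is an injective Boolean reflection. Let $h : L \rightarrow M$ be a homomorphism, and choose a Boolean localization $g : M \rightarrow B$. The Boolean point $gh$ factors through $R$. Hence the injection $g$ factors through $M \rightarrow M \sqcup_{L} R$, which proves statement 2. If $h$ is an epimorphism, then any two homomorphisms out of $B$ that agree on $\gen{gh}$ also agree on $g(M)$. So $g(M) \subseteq \gen{gh}$ by Lemma \ref{lem:amalgam}, and $|M| \le |\gen{gh}| \le |R|$. This proves statement 3.

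Now assume statement 2, and let $f : L \rightarrow B$ be a Boolean point. Choose a Boolean localization $B \sqcup_{L} R \rightarrow B'$. The resulting map $B \rightarrow B'$ is an injective complete homomorphism. It sends $f(L)$, and hence $\gen{f}$, into the image of $R$. Thus $|\gen{f}| \le |R|$, and $N^{3}L$ is Boolean by Theorem \ref{thm:main}.

Finally, statement 3 bounds the cardinalities of the algebras $\gen{f}$, by Lemma \ref{lem:barr}. So it also implies statement 1.
\end{proof}

\begin{remark}
In geometric terms, statement 2 says that $X$ is covered by a Boolean locale through a map that remains surjective after every pullback. Thus a Boolean localization always exists, but one that is stable under base change exists only when the height is at most $3$. Nothing is claimed here about the analogous question for topoi that are not localic.
\end{remark}

\begin{theorem}\label{thm:heights}
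The heights of frames are exactly $0$, $1$, $2$, $3$ and $\infty$.
\end{theorem}

The new content of this theorem is that no other value occurs. An example of height $3$ is worked out below to make the paper self-contained. Its space $Y$ is the space of Arhangel'ski\u{\i} and Franklin \cite{AF}, with an ultrafilter in place of the cofinite filter. Topologies whose opens are subtrees, like that of its space $X$, appear in the work of Sexton and Simmons \cite{SS}.

\begin{example}\label{ex:tree}
Let $T$ be the set of finite sequences of natural numbers, and write $T_{s}$ for the set of sequences that have $s$ as an initial segment. Fix a nonprincipal ultrafilter $\mathcal{U}$ on $\mathbb{N}$. Say that $W \subseteq T$ is \textbf{large at $s$} if $\{n : s^{\frown}n \in W\} \in \mathcal{U}$.

Let $M$ be the topology on $T$ consisting of the sets that are large at each of their elements. Let $L \subseteq M$ be the subframe consisting of those sets that are also closed under initial segments. For the rest of the paper, $X$ and $Y$ are the locales with frames $L$ and $M$.
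\end{example}

\begin{lemma}\label{lem:first}
There is an isomorphism $NL \cong M$.
\end{lemma}

\begin{proof}
Let $f$ be the inclusion of $L$ in the power set of $T$. This is a Boolean point. We show that $\bar{f}$ is injective with image $M$.

First, let $D$ be a nonempty sublocale of $X$, and put $U = j_{D}(0) \neq T$. Choose $s \notin U$ of least length. Then $V = U \cup T_{s}$ is in $L$. Suppose that $W \in L$ and $s \notin W$. Then $W$ is disjoint from $T_{s}$, so $W \cap V \subseteq U$. Consequently
$$
j_{D}(W) \cap V \subseteq j_{D}(W \cap V) \subseteq j_{D}(U) = U,
$$
and so $s \notin j_{D}(W)$. By Lemma \ref{lem:truth}(1), this means that $s \in \tv{D}_{f}$. Thus nonempty sublocales have nonempty truth values.

If $D \not\subseteq E$, then some part of $D$ is disjoint from $E$, by Lemma \ref{lem:diss}(4). Its truth value is a nonempty subset of $\tv{D}_{f} \setminus \tv{E}_{f}$. Hence $\bar{f}$ is injective.

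By Theorem \ref{thm:assembly}(2), the image of $\bar{f}$ consists of the unions of sets $V \setminus U$ with $U, V \in L$. Each such set is in $M$, because $T \setminus U$ contains all prolongations of its elements. Conversely, let $W \in M$ and $s \in W$. Put $U = T \setminus T_{s}$. Let $V$ be the union of $U$ with the set of those $t \in T_{s}$ whose initial segments in $T_{s}$, including $t$, all lie in $W$. Then $U, V \in L$ and $s \in V \setminus U \subseteq W$. So $W$ is in the image.
\end{proof}

\begin{lemma}\label{lem:last}
The frame $N^{2}M$ is Boolean, and $NM$ is not.
\end{lemma}

\begin{proof}
For each $s \in T$, the set $T \setminus \{s\}$ is in $M$. Its closed complement is a one-point sublocale of $Y$, also written $\{s\}$.

By Corollary \ref{cor:second}, the first claim follows once every nonempty sublocale $S$ of $Y$ is shown to have a Boolean part. If $S$ meets some $\{s\}$, then $\{s\}$ is such a part. Suppose that $S$ meets none of them. Let $F$ be a closed sublocale of $S$, and let $W \in M$ be the largest open that does not meet $F$.

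Let $s \notin W$, and suppose that $W$ is large at $s$. Then $W \cup \{s\}$ is in $M$, so it meets $F$. The intersection is disjoint from the open $T \setminus \{s\}$, because $W$ does not meet $F$. It is therefore contained in $\{s\}$, contrary to the assumption on $S$. Since $\mathcal{U}$ is an ultrafilter, it follows that $T \setminus W$ is large at each of its elements. Thus $W$ is complemented in $M$, so $\overline{F}$ is open in $Y$ and $F = S \cap \overline{F}$ is open in $S$. Every closed sublocale of $S$ is therefore open, and $S$ itself is Boolean.

For the second claim, let $g$ be the inclusion of $M$ in the power set of $T$. Theorem \ref{thm:assembly}(2) gives
$$
\bar{g}(j) = \bigcup_{W \in M} \big( j(W) \setminus W \big)
$$
for every nucleus $j$ on $M$. No singleton is in $M$, so $\neg\neg(T \setminus \{s\}) = T$ for each $s$. Hence $\bar{g}$ sends the nucleus $\neg\neg$ to $T$. If this nucleus had a complement $k$ in $NM$, then $\bar{g}(k)$ would be empty, and $k$ would be the identity nucleus. Then $\neg\neg$ would be the top nucleus, which is false because $\neg\neg\emptyset = \emptyset$.
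\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heights}]
By Theorem \ref{thm:main}, a height is either at most $3$ or equal to $\infty$. For the frame $L$ of Example \ref{ex:tree}, Lemmas \ref{lem:first} and \ref{lem:last} show that $N^{3}L$ is Boolean and $N^{2}L$ is not. So $L$, $NL$, $N^{2}L$ and $N^{3}L$ have heights $3$, $2$, $1$ and $0$. The free frame on countably many generators fails condition 4 of Theorem \ref{thm:main}, by Theorem \ref{thm:kripke}, and so it has height $\infty$.
\end{proof}

\end{document}
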